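# Monotone Hamiltonian torus manifolds of complexity one are Fano

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed positive monotone symplectic $2n$-manifold with an effective Hamiltonian $T^{n-1}$-action is equivariantly symplectomorphic to a Fano manifold. We also show that a compact complexity one space with trivial painting has an invariant Kähler structure, answering a question of Charton, Kessler and Tolman. Finally, we extend the Karshon–Tolman uniqueness theorem from tall spaces to all complexity one spaces, as they predicted.

## 1. Introduction

A *complexity one space* is a connected symplectic manifold $(M^{2n},\omega)$, $n\ge2$, with an effective Hamiltonian action of a torus $T$ of dimension $n-1$. Its moment map $\Phi$ is required to be proper as a map to a convex open set $\mathcal T\subset\mathfrak t^*$. An *isomorphism* is an equivariant symplectomorphism preserving moment maps.

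Put $\Delta=\Phi(M)$ and $M_y=\Phi^{-1}(y)/T$. Each $M_y$, $y\in\Delta$, is a point or a closed oriented surface. Accordingly, $y$ and the orbits over it are called *short* or *tall*. The space is *tall* if it has no short orbits. An orbit is *exceptional* if all nearby orbits in its moment fibre have strictly smaller stabilizer. The *skeleton* $S\subset M/T$ is the set of tall exceptional orbits.

The tall fibres form a topological surface bundle over $\Delta_{\rm tall}$ [KT1]. This base contains $\operatorname{int}\Delta$, so it is contractible, and there is an oriented trivialization
$$(\Phi,\pi):M_{\rm tall}/T\longrightarrow\Delta_{\rm tall}\times\Sigma .$$
A *painting* is a continuous map $f:S\to\Sigma$ such that $(\Phi,f)$ is injective. We say that $M$ has *trivial painting* if $\pi|_S$ is homotopic through paintings to a locally constant map.

### Results

**Theorem A.** *Let $M$ be a compact complexity one space with $c_1(M)=\lambda[\omega]$, $\lambda>0$. Then $M$ has a $T$-invariant integrable complex structure $J$ compatible with $\omega$. The manifold $(M,J)$ is Fano, and the action extends to a holomorphic action of $T_{\mathbb C}$.*

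**Theorem B.** *Every compact complexity one space with trivial painting has an invariant compatible integrable complex structure.*

**Theorem C.** *Two complexity one spaces $M,M'$ over $\mathcal T$ are isomorphic if and only if the following hold:*

1. *their Duistermaat–Heckman measures agree;*
2. *there is a homeomorphism $h:M_{\rm tall}/T\to M'_{\rm tall}/T$ preserving the moment maps, the orientations of the fibres, and the isotropy representations.*

*In particular, $M$ and $M'$ are isomorphic if and only if their tall parts are.*

Theorem A, boundedness of Fano manifolds [KMM] and Moser's theorem have the following consequence. In each dimension, compact complexity one spaces with $c_1=[\omega]$ have only finitely many symplectomorphism types.

### Previous work

Positive monotone manifolds need not be Kähler in dimension at least twelve [FP1]. Fine and Panov conjectured that a positive monotone six-manifold with a Hamiltonian circle action is diffeomorphic to a Fano threefold [FP2, Conjecture 1.4]. In complexity one, the best results I know are these.

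- In dimension four, Theorem A follows from Karshon's work [Ka].
- Sabatini and Sepe [SS] proved simple connectivity and Todd genus one in all dimensions.
- Charton, Sabatini and Sepe [CSS] proved Theorem A for tall spaces, all of which turn out to be toric.
- Charton and Kessler [CK] proved that six-dimensional GKM examples are diffeomorphic to Fano threefolds.

Theorem A removes the tallness, GKM and dimension hypotheses. It solves [CSS, Problem 1.1] in complexity one. It also proves the Fine–Panov conjecture, up to equivariant symplectomorphism, whenever the circle lies in a Hamiltonian two-torus. We make no claim about other circle actions.

Tolman [To] found complexity one spaces with no invariant Kähler structure. Charton, Kessler and Tolman showed that Kähler spaces have trivial paintings and asked about the converse [CKT, Question 1.5]. Liu [Li1] took a step towards it by constructing, for tall spaces, a toric model of each embedded piece of the skeleton. Theorem B answers the question.

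For tall spaces, Theorem C is due to Karshon and Tolman [KT2]. They state its last sentence as an expectation in [KT2, §1].

### Method

We use the idea behind Nozawa's theorem that five-dimensional $K$-contact manifolds of rank two are Sasakian [No], which builds on [Ka]. Near each chain of special orbits the action extends to a toric action. The manifold is then viewed as a fibre sum of these toric germs, and the complex structure is assembled from them.

In higher dimensions, chains become components of the skeleton. These can overlap themselves or wind around each other. Section 3 shows that monotonicity prevents this. Section 4 proves Theorem C. Section 5 assembles the toric germs into a Kähler manifold, which Theorem C identifies with $M$.

## 2. Local models

Let $S^1=\mathbb R/2\pi\mathbb Z$, and let $\Lambda$ be the cocharacter lattice of $T$. A function on $\mathfrak t^*$ is *integral affine* if it is affine with slope in $\Lambda$; its constant term is arbitrary. Write $f\equiv g$ if $f-g$ is integral affine. On $\operatorname{int}\Delta$ put
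$$D(y)=\operatorname{area}(M_y)/2\pi .$$
Up to a universal constant, this is the Duistermaat–Heckman density.

### 2.1. Normal form

We recall facts from [KT1, §§2, 5–7]; see also [Li2, §2]. An orbit $o$ over $x$, with stabilizer $H$, has a neighbourhood modelled on
$$Y=T\times_H\mathbb C^m\times\mathfrak h^0,\qquad \Phi[\tau,z,\nu]=x+\sum_j a_j\eta_j+\nu,\qquad a_j=\tfrac12|z_j|^2 .$$
Here $m=\dim H+1$, and the weights $\eta_j\in\mathfrak h^*$ are placed in $\mathfrak t^*$ using an inner product. The cone $\Gamma=\Phi(Y)$ agrees with $\Delta$ near $x$.

The group $H\subset(S^1)^m$ is the kernel of a character $\lambda\mapsto\lambda^\xi$, where $\xi\in\mathbb Z^m\setminus0$ is unique up to sign. Up to scale, $\sum\xi_j\eta_j=0$ is the only relation among the weights. Put $P=z^\xi$. A tall orbit $[\tau,z,\nu]$ in $Y$ is exceptional exactly when
$$\sum_{z_j=0}|\xi_j|\ge2. \tag{1}$$

**Tall models.** The orbit $o$ is tall exactly when we can take $\xi\ge0$, which we then do. In this case $(\Phi,P):Y/T\to\Gamma\times\mathbb C$ is a homeomorphism. It preserves fibre orientations and is a diffeomorphism away from the exceptional orbits. The skeleton lies in $\{P=0\}$ and projects onto a closed cone with vertex $x$, or is empty. If $o$ is not exceptional, then $\xi$ is a unit vector and $\Gamma$ determines the model.

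For a small convex neighbourhood $U$ of a tall value $x$, the charts $(\Phi,P)$ make $\Phi^{-1}(U)/T\to U\cap\Delta$ a proper map that is locally a smooth product. Patch the product connections and transport radially from $x$. This gives a trivialization
$$\Phi^{-1}(U)/T\cong(U\cap\Delta)\times\Sigma \tag{2}$$
which is smooth off the skeleton and equals $(\Phi,P)$ near each exceptional orbit over $x$. Over $U$ the skeleton is a finite disjoint union of *sheets* $S_i\times\{c_i\}$. Each $S_i$ is closed in $U$ and star-shaped about $x$.

**Short models.** If $\xi$ has entries of both signs, then $\Phi$ is proper on $Y$, and $M$ is identified with $Y$ over a neighbourhood of $x$. Over $y\in\Gamma$, the possible vectors $a$ form a segment parallel to $\xi$. The value $y$ is tall exactly when this segment is nondegenerate, and then $|P|$ increases along it from $0$ to $\infty$. Thus
$$(\Phi,P):Y_{\rm tall}/T\cong\Gamma_{\rm tall}\times\mathbb{CP}^1 .$$
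The skeleton has the form $(S^0\times\{0\})\cup(S^\infty\times\{\infty\})$. By (1), it is empty exactly when $\xi=e_i-e_j$ for some $i\ne j$.

**Lemma 2.1.** *In a short model put $u=\sum_{\xi_j>0}\xi_j\eta_j=\sum_{\xi_j<0}|\xi_j|\eta_j$. For every $\varepsilon>0$, each nonempty set among $\Gamma_{\rm tall},S^0,S^\infty$ is star-shaped about $x+\varepsilon u$.*

*Proof.* A value is tall exactly when it has a representation $x+\sum a_j\eta_j+\nu$ with $a\ge0$ and $a_j>0$ whenever $\xi_j\ne0$. This condition is convex. Averaging the two expressions for $u$ shows that $x+\varepsilon u$ satisfies it.

A value lies in $S^0$ exactly when it has a representation with $a_j>0$ whenever $\xi_j<0$, and with $\sum_{a_j=0}\xi_j\ge2$. These conditions survive convex combination with $x+\varepsilon\sum_{\xi_j<0}|\xi_j|\eta_j$. The case of $S^\infty$ is symmetric. ∎

### 2.2. Toric germs

The torus $\tilde T=(T\times(S^1)^m)/H$ makes $Y$ toric, and $\lambda^\xi$ identifies $\tilde T/T$ with $S^1$. Choose a splitting $\tilde T=T\times S^1$, with moment map $(y,s)$ and $s(o)=0$. Then
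$$a_j=\langle y-x,v_j\rangle+\xi_js,$$
where the vectors $(v_j,\xi_j)$ are part of a basis of $\Lambda\times\mathbb Z$. They are the primitive normals of the moment cone $\tilde\Gamma=\{a_j\ge0\}$. They define the embedding $(S^1)^m\to T\times S^1$, whose image meets $T$ in $H$. So $\tilde\Gamma$ determines the model.

In the tall case,
$$\tilde\Gamma=\{y\in\Gamma,\ s\ge-\psi_o(y)\},\qquad \psi_o(y)=\min_{\xi_j>0}\frac{\langle y-x,v_j\rangle}{\xi_j}.$$
Changing the splitting shears $\tilde\Gamma$ by an integral affine function. Hence the isotropy representation determines the germ $\psi_o$ up to $\equiv$. If $o$ is not exceptional, then $\psi_o\equiv0$.

In the short case,
$$\tilde\Gamma=\{y\in\Gamma,\ -\psi^0(y)\le s\le\psi^\infty(y)\},\qquad D=\psi^0+\psi^\infty,$$
with $\psi^0,\psi^\infty$ concave and piecewise affine.

The model of any other orbit of $Y$ is given by the facets of $\tilde\Gamma$ through its image. This has the following consequence.

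> **(∗)** If $o'$ is a tall orbit of $Y$ with $P(o')=0$, then $\psi_{o'}$ is, up to $\equiv$, the germ at $\Phi(o')$ of $\psi_o$ (of $\psi^0$ in a short model). The same holds for $P(o')=\infty$ and $\psi^\infty$.

The next lemma is the local fibre sum decomposition. Compare the compatibility condition in [KT3].

**Lemma 2.2.** *Near $x\in\operatorname{int}\Delta$ we have $D\equiv\sum_{o\in S\cap M_x}\psi_o$.*

*Proof.* Since $\Gamma=\mathfrak t^*$, all $\xi_j$ are positive in every model over $x$. Choose a small $\varepsilon>0$ and then a small neighbourhood $U$ of $x$. For each exceptional $o$, the set $\{s\le\varepsilon\}\cap\Phi^{-1}(U)$ lies in the chart at $o$, and $\tilde T$ acts freely on its boundary. Remove these sets by symplectic cutting [Le].

The result is a proper Hamiltonian $T$-manifold over $U$ with free action. Its reduced area is $2\pi\big(D-\sum_o(\varepsilon+\psi_o)\big)$. By the Duistermaat–Heckman theorem [DH], this is $2\pi$ times an integral affine function. ∎

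## 3. Monotone spaces have trivial paintings

**Proposition 3.1.** *A compact positive monotone complexity one space has trivial painting.*

*Proof.* Rescale so that $[\omega]=2\pi c_1$. The equivariant extensions of these two classes differ by a constant in $\mathfrak t^*$. Translate $\Phi$ to make them equal. Restriction to an orbit over $x$ gives the weight sum formula $x|_{\mathfrak h}=-\sum\eta_j$. Thus, for some $\nu\in\mathfrak h^0$,
$$(1-t)x=x+\sum_j t\,\eta_j+t\nu. \tag{3}$$
Taking $t=1$ shows that $0$ is interior to every local cone $\Gamma$. Hence $0\in\operatorname{int}\Delta$, and the segment from any tall value to $0$ consists of tall values.

Let $o\in S$ lie over $x$, and put $\mu=\max_j\xi_j$. Since $\sum\xi_j\eta_j=0$, we may replace the coefficient $t$ of $\eta_j$ in (3) by
$$a_j(t)=t\,(1-\xi_j/\mu)\ge0 .$$
For small $t$ this defines a path of orbits over $(1-t)x$, starting at $o$. The coordinates with $\xi_j=\mu$ vanish along it. Because $\sum\xi_j\ge2$, either $\mu\ge2$ or at least two indices have $\xi_j=\mu=1$. By (1), the path stays in $S$.

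By the description of the sheets after (2), lifts of paths to $S$ are unique, and a lift over a half-open interval extends to its endpoint. We can therefore continue the lift all the way to $0$. This defines maps
$$R_t:S\to S,\qquad R_0=\mathrm{id},\qquad\Phi\circ R_t=(1-t)\Phi,\qquad 0\le t\le1 .$$

To see that $R$ is continuous, let $o_k\to o$. Divide the segment from $\Phi(o)$ to $0$ into finitely many pieces, each inside a neighbourhood as in (2). By induction on the pieces, for large $k$ the lift from $o_k$ lies in the same sheet as the lift from $o$. So the lifts converge uniformly.

Uniqueness of lifts also shows that $R_t$ is injective on each fibre of $\Phi|_S$. Therefore $\pi\circ R_t$ is a homotopy through paintings. Its endpoint $\pi\circ R_1$ has finite image, so it is locally constant. ∎

## 4. Proof of Theorem C

Necessity is clear, so assume conditions 1 and 2. Then $\Delta=\Delta'$ and $D=D'$. By properness, $h$ extends to a homeomorphism $M/T\to M'/T$.

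A *$\Phi$-$T$-diffeomorphism* is an orientation-preserving equivariant diffeomorphism that preserves moment maps. We use two known results.

**(KT)** [KT1, Propositions 3.3 and 4.2]. Let $M,M'$ be complexity one spaces, not necessarily tall, with the same Duistermaat–Heckman measure. Suppose that for each of them the restriction $H^2(M/T;\mathbb Z)\to H^2(M_y;\mathbb Z)$ is injective for some regular value $y$. If some homeomorphism $M/T\to M'/T$ lifts near every orbit to a $\Phi$-$T$-diffeomorphism, then $M$ and $M'$ are isomorphic.

**(Surf)** Let $F$ be a finite subset of a closed oriented surface $\Sigma$. The inclusion $\mathrm{Diff}^+(\Sigma;F)\to\mathrm{Homeo}^+(\Sigma;F)$ of groups fixing $F$ pointwise is a weak homotopy equivalence. So are $SO(3)\to\mathrm{Homeo}^+(S^2)$ and $SO(2)\to\mathrm{Homeo}^+(S^2;F)$ for $\emptyset\ne F\subset\{0,\infty\}$. For $F=\emptyset$ see [Kn, Sm, Ep, Ha, EE]. The other cases follow from the evaluation fibrations.

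The cohomological hypothesis of (KT) always holds. Consider the Leray spectral sequence of the proper map $M/T\to\Delta$. The sheaf $R^0$ is constant. So is $R^1$: either the space is tall, or $\Sigma=S^2$ and $R^1=0$. As $\Delta$ is convex, $H^2(M/T;\mathbb Z)$ injects into $H^0(\Delta;R^2)$. The sheaf $R^2$ vanishes at short values and is locally constant on the connected set $\Delta_{\rm tall}$. A section is therefore determined by its value at one tall point.

It remains to deform $h$ to a map that lifts locally.

### 4.1. Matching the local models

**Lemma 4.1.** *At a short value $x$, the models of $M$ and $M'$ can be identified so that $h$ is the identity on the skeleton near $x$.*

*Proof.* Work over a small convex neighbourhood $U$ of $x$. By Lemma 2.1, the components of the skeleton are the nonempty sets among $S^0\times\{0\}$ and $S^\infty\times\{\infty\}$. After replacing $\xi'$ by $-\xi'$ if necessary, $h$ respects the labels $0$ and $\infty$.

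By (∗), $\psi^0-\psi'^0$ is locally integral affine on the connected set $U\cap\operatorname{int}\Delta$. It is therefore integral affine. It vanishes at $x$, so a change of splitting makes it zero. Then $D=D'$ gives $\psi^\infty=\psi'^\infty$. The cones $\tilde\Gamma$ agree, and hence so do the models. ∎

At a tall value $x$, use the same model for each exceptional orbit $o$ over $x$ and for $h(o)$. After composing with a diffeomorphism of $\Sigma$, the trivializations (2) of $M$ and $M'$ have the same marked points $c_i$ and the same coordinates $P$ around them. Again $h$ is the identity on the skeleton near $x$.

### 4.2. Families

Let $W\subset\mathbb R^k\times\mathcal T$ be open. A *family* over $W$ is a continuous map
$$g:\{(b,o)\in\mathbb R^k\times M/T:(b,\Phi(o))\in W\}\longrightarrow M'/T$$
such that, for each $(b,y)\in W$, the map $g(b,\cdot)$ is an orientation-preserving homeomorphism $M_y\to M'_y$ agreeing with $h$ on the skeleton. The family is *smooth* if, near every $(b,o)$, it is induced by a smooth family $f_b$ of $\Phi$-$T$-diffeomorphisms between invariant open sets.

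**Lemma 4.2.** *Substituting a smooth function $b=\beta(b',y)$ into a smooth family gives a smooth family.*

*Proof.* The new local lift is $p\mapsto f_{\beta(b',\Phi(p))}(p)$. It is smooth and equivariant, preserves moment maps, and is injective on each moment fibre. Its differential is
$$df_b\circ(1+V\circ d\Phi),\qquad V=(df_b)^{-1}\circ\partial_bf_b\circ\partial_y\beta .$$
Differentiating $\Phi'\circ f_b=\Phi$ in $b$ gives $d\Phi\circ V=0$. So $V\circ d\Phi$ has square zero, and the differential is invertible and preserves orientation. ∎

Write $I=[0,1]$. All deformations below are taken to be stationary near their endpoints.

**Proposition 4.3.** *Let $g$ be a family near $I^k\times\{x\}$ that is smooth near $\partial I^k\times\{x\}$. After shrinking its domain, $g$ can be deformed through families to a smooth family. Near $\partial I^k\times\{x\}$ the deformation is itself a smooth family, with time as an extra parameter.*

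*Proof.* We may assume $x\in\Delta$. Use the identifications of §4.1, and call a family *standard* if it has the following form.

- For tall $x$: $(y,w)\mapsto(y,g_b(w))$, where $g_b$ is a smooth family of diffeomorphisms of $\Sigma$ that are rotations on fixed discs about the $c_i$.
- For short $x$: $(y,P)\mapsto(y,g_b(P))$, where $g_b\in G$ depends smoothly on $b$. Here $G=SO(3)$ if $\xi=e_i-e_j$, and $G=SO(2)$ otherwise.

Two coordinate characters of $H$ coincide only if $\xi=e_i-e_j$. Consequently the unitary maps commuting with $H$ act on $P$ through the full rotation group in a tall model, and through all of $G$ in a short model. Near a non-exceptional orbit, $P$ is a coordinate fixed by $H$, so any smooth family of fibrewise diffeomorphisms lifts by acting on that coordinate. Hence standard families are smooth.

*Step 1: linearization at an exceptional orbit over $x$.* This includes the case of a short orbit. Let $f$ be a local lift of a member of a smooth family. It preserves the central orbit of $Y$. Put $\delta_t[\tau,z,\nu]=[\tau,tz,t^2\nu]$.

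The maps $\delta_t^{-1}f\delta_t$ are $\Phi$-$T$-diffeomorphisms. Since $f$ preserves $\nu$, Hadamard's lemma shows that they extend smoothly to $t=0$, with limit
$$[\tau,z,\nu]\longmapsto[\tau_0\tau,Lz,\nu].$$
The real linear map $L$ commutes with $H$, preserves its moment map, and has positive determinant.

Polarizing the moment map gives $\omega(Lz,L\zeta w)=\omega(z,\zeta w)$ for $\zeta\in\mathfrak h$. So $L$ is symplectic on the sum of the nonzero weight spaces. The zero weight space has complex dimension at most one, and $L$ preserves its orientation. Thus $L(L^{\mathsf T}L)^{-t/2}$, $t\in I$, is a path of maps with the same properties, ending at a unitary map.

The induced deformation on $Y/T$ does not depend on the lift. For the rescaling this is clear. For the second part, suppose $L$ and $L'$ induce the same map on $\mathbb C^m/H$. Then $L^{-1}L'$ preserves each $|z_j|$, so by the previous paragraph it is diagonal and unitary. It also preserves the $H$-orbit of $(1,\dots,1)$, so it belongs to $H$.

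The whole deformation depends smoothly on parameters. On compact parameter sets it is defined on a uniform neighbourhood of the orbit. It is stationary on the skeleton, which is discrete in each fibre.

*Step 2: near a compact parameter set, a smooth family deforms smoothly to a standard one.* For short $x$, this is Step 1.

For tall $x$, let $g_{b,t}$ be the deformation from Step 1 near an exceptional orbit. Local lifts of $g_b^{-1}g_{b,t}$ are generated by invariant vector fields annihilated by $d\Phi$. Multiply these fields by a fixed invariant bump function equal to one near the orbit, and integrate. The induced isotopy of the quotient is independent of the lifts, as one checks on the dense set of free orbits.

Precompose $g_b$ with these isotopies and shrink $U$. The family is now a rotation independent of $y$ on a disc about each $c_i$, and is a smooth family of fibrewise diffeomorphisms elsewhere. Replace the fibre map over $y$ by the fibre map over $(1-t)y+tx$. This deforms the family smoothly to a standard one.

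*Step 3: the general family.* Apply Step 2 near $\partial I^k$, multiplying the time parameter by a cutoff function of $b$. We may then assume that $g$ is standard near $\partial I^k$. All remaining deformations are stationary there.

If $x$ is tall, replace the fibre map over $y$ by that over $(1-t)y+tx$. This is a deformation through families because each $S_i$ is star-shaped about $x$. It ends at a continuous map from the parameter space to $\mathrm{Homeo}^+(\Sigma;\{c_i\})$. By (Surf) and smooth approximation, deform this map, relative to a neighbourhood of $\partial I^k$, to a smooth family of diffeomorphisms. Then make these rotations near the $c_i$ by Steps 1 and 2 for the trivial torus. With sufficiently small bump functions, nothing changes near $\partial I^k$. The result is standard.

If $x$ is short, choose $y_0=x+\varepsilon u\in U$ as in Lemma 2.1. Replace the fibre map over each tall $y$ by that over $(1-t)y+ty_0$. By that lemma, this is a deformation through families. Continuity at short fibres is automatic, since they are points and $\Phi$ is proper.

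We obtain a map to $\mathrm{Homeo}^+(S^2;F)$, where $F\subset\{0,\infty\}$ is the skeleton over $y_0$. The set $F$ is empty exactly when $G=SO(3)$. By (Surf), this map deforms, relative to a neighbourhood of $\partial I^k$, to a smooth map into $G$. ∎

### 4.3. Gluing

The following argument is modelled on Gromov's theory of flexible sheaves [Gr].

Let $\mathcal F(W)$ be the set of continuous homotopies $(g_t)_{t\in I}$ of families over $W$ with $g_0=h$ and $g_1$ smooth. This is a sheaf. By Lemma 4.2, it is closed under smooth substitutions of parameters.

Call a compact set $K\subset\mathcal T$ *good* if, for every $k\ge0$, every germ of a section of $\mathcal F$ along $\partial I^k\times K$ extends to a germ along $I^k\times K$. For $k=0$, this says that a section exists near $K$.

**Points are good.** Let $(g_t)$ be given near $\partial I^k\times\{x\}$. Choose a cutoff $\chi(b)$ supported in its domain and equal to one near $\partial I^k$. The homotopy $g_{t\chi(b)}$ extends by $h$ over $I^k$.

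Follow it by the deformation of Proposition 4.3. This gives $(\tilde g_t)_{t\in[0,2]}$, where $\tilde g_2$ is smooth and $(\tilde g_t)_{t\in[1,2]}$ is a smooth family over a neighbourhood $N$ of $\partial I^k$. Choose a cutoff $\chi'$ supported in $N$ and equal to one near $\partial I^k$. Then $\tilde g_{t(2-\chi'(b))}$, $t\in I$, is the required extension.

**Joining extensions.** Suppose a boundary germ has extensions $\sigma_1$ over $K_1$ and $\sigma_2$ over $K_2$, and that $K_1\cap K_2$ is good. Goodness for $k+1$ gives a section $\sigma(b,v,y)$ interpolating from $\sigma_1$ at $v=0$ to $\sigma_2$ at $v=1$. It is defined for $y$ in a neighbourhood $N$ of $K_1\cap K_2$, and equals the given germ for $b$ near $\partial I^k$.

Choose a smooth $\chi:\mathcal T\to I$ equal to $0$ near $K_1\setminus N$ and to $1$ near $K_2\setminus N$. Then $\sigma(b,\chi(y),y)$ glues with $\sigma_1$ and $\sigma_2$ to an extension over $K_1\cup K_2$.

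**Finite unions of boxes are good.** Boxes here are closed and axis-parallel. For one box $K'\times[\alpha,\beta]$, use induction on its dimension. A boundary germ extends over each slice $K'\times\{t\}$, hence over a thin slab around it. Subdivide into finitely many such slabs and join the extensions along their common slices. Finite unions follow by induction on the number of boxes, since intersections of boxes are boxes.

**There is a global section.** Exhaust $\mathcal T$ by finite unions of boxes with $K_j\subset\operatorname{int}K_{j+1}$. Given a section near $K_j$, choose any section near $K_{j+1}$. Goodness for $k=1$ interpolates between them over a neighbourhood $N$ of $K_j$. Substitute a function that is $0$ near $K_j$ and $1$ outside a compact subset of $N$. This extends the first section to a neighbourhood of $K_{j+1}$ without changing it near $K_j$.

The endpoint $g_1$ of the resulting global section is a homeomorphism $M/T\to M'/T$ that lifts near every orbit. Now (KT) proves Theorem C. ∎

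## 5. Proof of Theorems B and A

Let $M$ be compact with trivial painting.

### 5.1. Extracting the toric data

**Lemma 5.1.** *The trivialization $\pi$ can be chosen locally constant on $S$.*

*Proof.* Let $f_t$ be a homotopy through paintings from $\pi|_S$ to a locally constant map. Give $\Sigma$ a smooth structure and a metric.

The map $S\to\Delta_{\rm tall}$ is proper and locally injective. Hence, for distinct $o,o'$ over $y$, the distance between $f_t(o)$ and $f_t(o')$ is bounded below by a positive continuous function of $y$. Make $f_t$ stationary near its endpoints, and mollify in $t$ with a sufficiently small width depending on $y$. We may thus assume that $\partial_tf_t$ exists and is continuous.

There are smooth vector fields on $\Sigma$, depending continuously on $(t,y)$, which take the value $\partial_tf_t(o)$ at $f_t(o)$ for every $o\in S$ over $y$. Indeed, locally in $I\times\Delta_{\rm tall}\times\Sigma$ at most one sheet is involved, and Tietze's theorem supplies a field that is constant in a chart of $\Sigma$. These local fields patch by a partition of unity. Their flow carries $f_0$ to $f_1$. Compose $\pi$ with this flow. ∎

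From now on, denote tall orbits of $M$ by pairs $(y,c)\in\Delta_{\rm tall}\times\Sigma$.

**Lemma 5.2.** *There are distinct points $c_1,\dots,c_r\in\Sigma$, $r\ge2$, and concave piecewise affine functions $\Psi_1,\dots,\Psi_r$ on $\Delta$, such that:*

*(a) $\pi(S)\subset\{c_1,\dots,c_r\}$, and $\Psi_i\equiv\psi_{(y,c_i)}$ near every tall value $y$;*

*(b) near each short value, there are $i\ne k$ with $\Psi_i\equiv\psi^0$, $\Psi_k\equiv\psi^\infty$, and $\Psi_l\equiv0$ for all other $l$;*

*(c) $\sum_i\Psi_i=D$.*

*Proof.* By compactness of $\Delta$ and §2.1, the skeleton has finitely many components. So $\pi(S)$ is finite. Enlarge it if necessary to have at least two points.

Each sheet has constant $\pi$-value. By (∗), for fixed $i$ the germs $\psi_{(y,c_i)}$ therefore agree locally up to integral affine functions. Since $\operatorname{int}\Delta$ is simply connected, they are represented by a single function $\Psi_i$ on $\operatorname{int}\Delta$.

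Let $x$ be a boundary point and $U$ a small convex neighbourhood. If $x$ is tall, (∗) gives $\Psi_i\equiv\psi_{(x,c_i)}$ on the connected set $U\cap\operatorname{int}\Delta$.

If $x$ is short, each nonempty branch $S^0,S^\infty$ is connected over $U$ and so has a single $\pi$-value. If both are nonempty, these values differ, because both branches have an orbit over $x+\varepsilon u$. An empty branch has integral affine $\psi$, and we assign to it any index not assigned to the other branch. Now (∗) gives (b) on $U\cap\operatorname{int}\Delta$.

Thus each $\Psi_i$ extends to a concave piecewise affine function on $\Delta$, and (a) and (b) hold. By Lemma 2.2, $D-\sum\Psi_i$ is integral affine. Add it to $\Psi_1$. ∎

Extend $D$ continuously to $\Delta$ by (c). It vanishes at short values. It is positive at tall values, because a tall chart gives $D\ge\varepsilon+\psi_o$ nearby.

The functions $\Psi_i$ are a real version of the divisorial polytopes of Ilten and Süß [IS]. The equations used below are the trinomials that describe Cox rings in complexity one [HS]. We verify directly everything we need.

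### 5.2. The Kähler model in genus zero

Consider the polytope
$$\Pi=\Big\{(y,s)\in\Delta\times\mathbb R^r:\ s_i\ge-\Psi_i(y),\ \sum_is_i=0\Big\}$$
in the dual Lie algebra of $\hat T=T\times\big((S^1)^r/S^1\big)$. Its facets are of two kinds.

- Each affine piece of $\Psi_i$ gives a facet with defining function $\ell_{ij}=\langle y,v_{ij}\rangle+\xi_{ij}s_i+\text{const}$. Here $(v_{ij},\xi_{ij})$ is primitive and $\xi_{ij}>0$.
- Each facet of $\Delta$ on which $D$ is not identically zero gives a facet with defining function $\ell_{0j}(y)$, of primitive slope.

Let $N$ be the number of facets, and let $K$ be the kernel of the surjection $(S^1)^N\to\hat T$ defined by the normals. As in Delzant's construction,
$$Z=\{z\in\mathbb C^N:\ \tfrac12|z_{ij}|^2=\ell_{ij}(y,s)\text{ for all }i,j,\text{ for some }(y,s)\in\Pi\}$$
is a compact level set of the moment map of $K$.

Put $P_i=\prod_jz_{ij}^{\xi_{ij}}$ for $1\le i\le r$, and $\mathbf P=(P_1,\dots,P_r)$. The preimage of $T$ in $(S^1)^N$ is
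$$Q=\{\lambda:P_1(\lambda)=\dots=P_r(\lambda)\}.$$

Identify $\Sigma$ with $\mathbb{CP}^1$, preserving orientation. Linear forms vanishing at $c_1,\dots,c_r$ embed it as a line $\mathbb P(E)\subset\mathbb{CP}^{r-1}$. This line meets the $i$-th coordinate hyperplane exactly at $c_i$. Define
$$\hat X=\{z\in\mathbb C^N:\mathbf P(z)\in E\},\qquad X=(\hat X\cap Z)/K .$$
The torus $T=Q/K$ acts on $X$.

**Claim 1.** *$X$ is a compact Kähler manifold with moment map $y$. Over a tall value $y$ of $M$, the isotropy representation at $[z]$ equals that of the orbit $(y,[\mathbf P(z)])$ of $M$.*

Let $z\in\hat X\cap Z$ lie over $(y,s)$, and let $A$ index its vanishing coordinates. Note that $P_i(z)=0$ exactly when $s_i=-\Psi_i(y)$, and that $\sum_i(s_i+\Psi_i(y))=D(y)$. Choose two indices as follows.

- If $y$ is tall, then $\mathbf P(z)\ne0$, so at most one $P_i(z)$ vanishes. Choose $i$ with $P_l(z)\neq0$ for all $l\ne i$, and choose any $k\ne i$.
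- If $y$ is short, all $P_l(z)$ vanish. Choose $i,k$ by Lemma 5.2(b). Each other $P_l$ has exactly one vanishing variable, say $z_l$, and its exponent is one.

In both cases $\hat X$ is defined by $r-2$ equations
$$P_l=\alpha_lP_i+\beta_lP_k\qquad(l\ne i,k),$$
and $dP_l\ne0$ at $z$ for these $l$. The monomials involve disjoint sets of variables, so the equations have independent differentials. Thus $\hat X$ is smooth at $z$.

The group $K$ acts freely at $z$ if the normals indexed by $A$ are part of a lattice basis. We check this in three cases.

*Case 1: $y$ is tall and $P_i(z)=0$.* These normals lie in the direct summand $\Lambda\times\mathbb Ze_i$. By Lemma 5.2(a), they are, up to shear, the normals of the cone $\tilde\Gamma$ of the orbit $(y,c_i)$. So they are part of a basis. Moreover,
$$Q_z=\{\lambda\in(S^1)^A:P_i(\lambda)=1\}$$
maps isomorphically onto the stabilizer of that orbit. It acts trivially on the normal space of $\hat X$, since it fixes every $P_l$. Hence its representation on $T_{[z]}X$ is $\mathbb C^A$ plus a trivial summand, as in $M$.

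*Case 2: $y$ is tall and no $P_l(z)$ vanishes.* The normals are those of $\Delta$ at $y$. They are part of a basis by the non-exceptional model of $M$. Here $Q_z=(S^1)^A$, and the representation is again $\mathbb C^A$ plus a trivial summand. This is the non-exceptional model.

*Case 3: $y$ is short.* The normals belonging to the variables $z_l$ have the form $(v_l,e_l)$, $l\ne i,k$. They span a direct summand with quotient $\Lambda\times\mathbb Z$. Near $y$, the corresponding face of $\Pi$ is
$$\{-\Psi_i\le s_i\le D-\Psi_i\},$$
which is the cone $\tilde\Gamma$ of the short orbit, up to shear and translation. The remaining normals map to the primitive normals of this cone. So together they are part of a basis.

Kähler reduction now proves Claim 1.

**Claim 2.** *If $y$ is short for $M$, then $X_y$ is a point. If $y$ is tall, then $[\mathbf P]:X_y\to\mathbb P(E)$ is an orientation-preserving homeomorphism.*

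If $y$ is short, then $s$ and all moduli $|z_{ij}|$ are determined. Each $P_i$ has a vanishing variable, whose phase can be chosen freely. So $Q$ acts transitively on the possible $z$.

If $y$ is tall, then $|P_i|$ increases strictly from $0$ to $\infty$ as a function of $s_i\in[-\Psi_i(y),\infty)$. Since $D(y)>0$, for each $w\in E\setminus0$ there is exactly one $t>0$ for which the solutions of $|P_i|=t|w_i|$ satisfy $\sum s_i=0$. This determines all the moduli. The points with these moduli and with $[\mathbf P]=[w]$ form one $Q$-orbit. Thus $[\mathbf P]$ is a continuous bijection of compact spaces. It preserves orientation because it is induced by a holomorphic map.

It follows that $X$ is connected. Its generic orbit is free by Case 2, so it is a complexity one space.

**Claim 3.** *$X$ and $M$ have the same Duistermaat–Heckman measure.*

Fix a generic $y\in\operatorname{int}\Delta$. Away from the points $c_i$, the reduced form on $X_y$ is
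$$\sum_{i,j}d\ell_{ij}\wedge d\arg z_{ij}=d\beta,\qquad\beta=\sum_is_i\,d\arg P_i .$$
The form $\beta$ descends to $X_y\setminus\{c_1,\dots,c_r\}$ because $\sum s_i=0$. Near $c_i$, write $\beta=\sum_{l\neq k} s_l\,d\arg(P_l/P_k)$ with $k\ne i$. Its integral around a shrinking positively oriented circle about $c_i$ tends to $2\pi s_i(c_i)=-2\pi\Psi_i(y)$. By Stokes' theorem,
$$\operatorname{area}(X_y)=2\pi\sum_i\Psi_i(y)=2\pi D(y).$$

### 5.3. Positive genus

If $\Sigma$ has positive genus, there are no short values, because tall fibres near a short value are spheres. Choose $0<\varepsilon<\min_\Delta D$, replace $\Psi_1$ by $\Psi_1-\varepsilon$, and form $\Pi,Z,K,\mathbf P$ as above. Give $\Sigma$ a Kähler structure of area $2\pi\varepsilon$.

The degree zero bundle $\mathcal O(c_i-c_1)$ is flat unitary. So the universal cover $\tilde\Sigma$ carries a meromorphic function $\gamma_i$, with divisor the lift of $c_i-c_1$, that transforms by a unitary character of $\pi_1\Sigma$. Take $\gamma_1=1$. The map
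$$\gamma=[\gamma_1:\dots:\gamma_r]:\tilde\Sigma\to\mathbb{CP}^{r-1}$$
meets the $i$-th coordinate hyperplane exactly over $c_i$, and does so transversally. Set
$$X=\Big(\{(w,z)\in\tilde\Sigma\times Z:[\mathbf P(z)]=\gamma(w)\}/K\Big)\Big/\pi_1\Sigma .$$
Here $\pi_1\Sigma$ acts on $Z/K$ through these characters, viewed in $(S^1)^r/S^1\subset\hat T$. We use the product Kähler form on $\tilde\Sigma\times\mathbb C^N$.

Choose $i,k$ as for tall values in Claim 1. The local equations are $P_l=(\gamma_l/\gamma_k)(w)P_k$ for $l\ne k$. Each equation with $P_l(z)\ne0$ has nonzero derivative in its own variables. If $P_i(z)=0$, the $i$-th equation has nonzero $w$-derivative and does not involve those variables. So the equations are independent.

The equations are also invariant under the stabilizer. The rest of Claims 1 and 2 therefore applies unchanged, with $X_y\to\Sigma$ induced by $w$. In Claim 3, the form on $\Sigma$ adds $2\pi\varepsilon$ to each reduced area, which restores the original function $D$.

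### 5.4. Conclusion

In either genus, Claim 2 and properness identify $X_{\rm tall}/T$ with $\Delta_{\rm tall}\times\Sigma$, and hence with $M_{\rm tall}/T$. This identification preserves moment maps and fibre orientations. It preserves isotropy representations by Claim 1, and the Duistermaat–Heckman measures agree by Claim 3.

Theorem C gives an isomorphism $M\cong X$. Pulling back the complex structure proves **Theorem B**. ∎

If $M$ is positive monotone, Proposition 3.1 and Theorem B give an invariant compatible integrable $J$. The class $c_1(M,J)$ contains the Kähler form $\lambda\omega$, so the anticanonical bundle is ample by Kodaira's theorem. The automorphism group of a compact complex manifold is a complex Lie group, so the action extends to $T_{\mathbb C}$. This proves **Theorem A**. ∎

## References

- [CK] I. Charton, L. Kessler, *Monotone symplectic six-manifolds that admit a Hamiltonian GKM action are diffeomorphic to smooth Fano threefolds*, arXiv:2308.10541.
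- [CKT] I. Charton, L. Kessler, S. Tolman, *Kähler complexity one Hamiltonian T-manifolds have trivial paintings*, preprint, 2026. Question 1.5 is cited as reported in [Li1].
- [CSS] I. Charton, S. Sabatini, D. Sepe, *Compact monotone tall complexity one T-spaces*, arXiv:2307.04198.
- [DH] J. Duistermaat, G. Heckman, *On the variation in the cohomology of the symplectic form of the reduced phase space*, Invent. Math. 69 (1982).
- [EE] C. Earle, J. Eells, *A fibre bundle description of Teichmüller theory*, J. Differential Geom. 3 (1969).
- [Ep] D. Epstein, *Curves on 2-manifolds and isotopies*, Acta Math. 115 (1966).
- [FP1] J. Fine, D. Panov, *Hyperbolic geometry and non-Kähler manifolds with trivial canonical bundle*, Geom. Topol. 14 (2010).
- [FP2] J. Fine, D. Panov, *Circle-invariant fat bundles and symplectic Fano 6-manifolds*, J. London Math. Soc. 91 (2015).
- [Gr] M. Gromov, *Partial Differential Relations*, Springer, 1986.
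- [Ha] M.-E. Hamstrom, *Homotopy groups of the space of homeomorphisms on a 2-manifold*, Illinois J. Math. 10 (1966).
- [HS] J. Hausen, H. Süß, *The Cox ring of an algebraic variety with torus action*, Adv. Math. 225 (2010).
- [IS] N. Ilten, H. Süß, *Polarized complexity-1 T-varieties*, Michigan Math. J. 60 (2011).
- [Ka] Y. Karshon, *Periodic Hamiltonian flows on four dimensional manifolds*, Mem. Amer. Math. Soc. 141 (1999).
- [KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).
- [Kn] H. Kneser, *Die Deformationssätze der einfach zusammenhängenden Flächen*, Math. Z. 25 (1926).
- [KT1] Y. Karshon, S. Tolman, *Centered complexity one Hamiltonian torus actions*, Trans. Amer. Math. Soc. 353 (2001), arXiv:math/9911189.
- [KT2] Y. Karshon, S. Tolman, *Complete invariants for Hamiltonian torus actions with two dimensional quotients*, J. Symplectic Geom. 2 (2003), arXiv:math/0202167.
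- [KT3] Y. Karshon, S. Tolman, *Classification of Hamiltonian torus actions with two dimensional quotients*, Geom. Topol. 18 (2014), arXiv:1109.6873.
- [Le] E. Lerman, *Symplectic cuts*, Math. Res. Lett. 2 (1995).
- [Li1] Y. Liu, *Tall complexity one spaces with k-colorable skeleton*, arXiv:2607.00441.
- [Li2] Y. Liu, *Skeletons and toric extensions of maximally short complexity one spaces*, arXiv:2607.28837.
- [No] H. Nozawa, *Five dimensional K-contact manifolds of rank 2*, arXiv preprint, July 2009.
- [Sm] S. Smale, *Diffeomorphisms of the 2-sphere*, Proc. Amer. Math. Soc. 10 (1959).
- [SS] S. Sabatini, D. Sepe, *On topological properties of positive complexity one spaces*, arXiv:1905.13041.
- [To] S. Tolman, *Examples of non-Kähler Hamiltonian torus actions*, Invent. Math. 131 (1998).
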